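# Cutoff for the interchange process on every vertex-transitive graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** Place a card on each vertex of a graph and swap cards along edges at random. We prove that this shuffle has total-variation cutoff on every growing sequence of connected vertex-transitive graphs, with arbitrary degrees and invariant weights, and on random regular graphs. On tori of any dimension and on the hypercube, the cutoff time is $\frac12t_{\rm rel}\log n$. For decks with repeated cards of $n^{o(1)}$ types, including the exclusion process at positive density, we prove cutoff at $\frac12t_{\rm rel}\log n$ on all these graphs, expanders included.

## 1. Introduction

Let $G$ be a connected weighted graph on a set $V$ of $n$ sites, with symmetric rates $c(x,y)\ge0$ and $c(x,x)=0$. Each site holds one card, and the cards at $x$ and $y$ are swapped at rate $c(x,y)$. With distinct cards this is the *interchange process*. With two types of cards it is the *exclusion process*.

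Write $d(t)$ for the worst-case total-variation distance to uniformity, and $t_{\rm mix}(p)=\inf\{t:d(t)\le p\}$. A sequence of chains has *cutoff* if $t_{\rm mix}(p)/t_{\rm mix}(p')\to1$ for all $p,p'\in(0,1)$.

Shen [S1, S2] determined how repeated cards change the cutoff of random transpositions, which is the case of the complete graph. That work, like [DS] and [Te], relies on conjugacy invariance. We ask whether cutoff, with or without repeated cards, persists on general geometries.

### Previous results

**Distinct cards.** Cutoff was known for particular families. These include the complete graph [DS], the star [Di], the path [La1], paths with inhomogeneous rates [TY], and the cycle [De]. Wilson [W] proved lower bounds for grids and the hypercube. Hermon and Salez [HS] found the order of the mixing time on the hypercube and posed cutoff as an open problem. To our knowledge, cutoff was not known on the two-dimensional torus, on the hypercube, or on any bounded-degree expander. (We understand that the earlier announcement [CM] was withdrawn.)

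**Two types.** Lacoin treated the path and the cycle [La1, La2]. Tori of fixed dimension were treated by Chen [C] and by Hermon, Kozma and Salez [HKS]. The latter cover all graphs whose return probabilities at time $u\,t_{\rm rel}$ are $O_u(1/n)$, and explicitly leave expanders and the hypercube open.

**General graphs.** Caputo, Liggett and Richthammer [CLR] proved that the interchange process has the same spectral gap as a single card. Oliveira [O] conjectured that $t_{\rm mix}=O(t_{\rm rel}\log n)$. Following Alon and Kozma [AK], Hermon and Salez [HS] conjectured a comparison with the complete graph that implies this bound. For the recent work on these two conjectures, see Alon [A]. Estimates up to constants do not by themselves give cutoff.

### New results

Let $hf(x)=\sum_yc(x,y)(f(x)-f(y))$ be the Laplacian, with eigenvalues $0=\lambda_0<\lambda_1\le\dots\le\lambda_{n-1}$. Put
$$\lambda=\lambda_1=1/t_{\rm rel},\qquad T=t_{\rm rel}\log n,\qquad P_t=e^{-th},\qquad z(t)=\sum_{i\ge1}e^{-\lambda_it}.$$
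Let $\Pi_\Lambda$ be the spectral projection of $h$ onto $[0,\Lambda)$. All asymptotics refer to a sequence of graphs with $n\to\infty$.

Call the sequence **delocalized** if there is $K=n^{o(1)}$ such that
$$\Pi_\Lambda(x,x)\le \frac Kn\operatorname{rank}\Pi_\Lambda\qquad\text{for all }x\in V,\ \Lambda>0.$$
Every vertex-transitive weighted graph satisfies this with $K=1$. The condition also holds if $h$ has an orthonormal eigenbasis with sup-norms at most $n^{-1/2+o(1)}$. This covers boxes of fixed dimension. By Huang and Yau [HY], it covers random regular graphs of any fixed degree at least $3$, with high probability.

Label the cards by their initial sites, and let $\sigma_t(x)$ be the position of card $x$. Let $\mu_t$ be the law of $\sigma_t$, and $D(t)$ its relative entropy with respect to the uniform law. Define $t_*$ and $t_{\rm ent}$ by
$$n\,z(2t_*)=1,\qquad t_{\rm ent}=\inf\{t:D(t)\le n\}.$$
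Since $e^{-\lambda t}\le z(t)\le ne^{-\lambda t}$, we have $T/2\le t_*\le T$.

**Theorem 1 (universal cutoff).** *The interchange process has cutoff on every delocalized sequence of graphs, in particular on every sequence of vertex-transitive graphs. For each $p\in(0,1)$,*
$$t_{\rm mix}(p)=(1+o(1))\max(t_*,t_{\rm ent}).$$

Say that the sequence has **few slow modes** if $\operatorname{rank}\Pi_{A\lambda}=n^{o(1)}$ for every fixed $A$.

**Theorem 2 (location).** *Consider a delocalized sequence and fix $p\in(0,1)$.*

*(a) If it has few slow modes, then $t_{\rm mix}(p)\sim\frac12t_{\rm rel}\log n$.*

*(b) If $\lambda_{n-1}/\lambda_1\to1$, then $t_{\rm mix}(p)\sim t_{\rm rel}\log n$.*

Every sequence of tori $\mathbb Z_M^d$ with $M^d\to\infty$ has few slow modes. Indeed, an eigenvalue below $A\lambda$ involves at most $A$ nonzero frequencies, each of size $O(\sqrt A)$, and $d\le\log_2n$. With unit edge rates we obtain
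$$t_{\rm mix}\sim\frac{d\log M}{4-4\cos(2\pi/M)}\ \text{ on }\mathbb Z_M^d\ (M\ge3),\qquad t_{\rm mix}\sim\frac{d\log 2}{4}\ \text{ on }\{0,1\}^d.$$
Theorem 2 also recovers the cutoff times of the path, the cycle and the complete graph.

**Theorem 3 (repeated cards).** *Consider a delocalized sequence, and a deck with $m$ types in which $n^{1-o(1)}$ cards are not of the most frequent type. Suppose that $m=n^{o(1)}$, or that the graphs have few slow modes. Then the shuffle has cutoff at $\frac12t_{\rm rel}\log n$.*

*For $m=n^{o(1)}$ the upper bound holds on every sequence of connected graphs, even in $\chi^2$-distance.*

The case $m=2$ settles the exclusion process on the hypercube, on vertex-transitive expanders and on random regular graphs.

The main tool holds on every graph. Let $\Omega_k\subset V^k$ be the set of tuples with distinct entries, and let $-L$ be the generator of $k$ labelled cards on $\Omega_k$. We extend functions on $\Omega_k$ by zero to $V^k$. For a matrix $X$ on $V$, let $X_i$ denote its action on coordinate $i$.

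**Theorem 4 (dilute comparison).** *For every $\delta\in(0,1)$ there is $\rho(\delta)\in(0,\frac12)$ with the following property. For any connected weighted graph, any $\Lambda>0$ and $k\ge1$ with $k\max_x\Pi_\Lambda(x,x)\le\rho(\delta)$, and any $F\in\ell^2(\Omega_k)$,*
$$\langle F,LF\rangle\ \ge\ \Big\langle F,\sum_{i=1}^k\min(h,\Lambda)_iF\Big\rangle-\delta\Lambda k\|F\|^2 .$$

One question remains open. For distinct cards on bounded-degree expanders we prove cutoff, but do not identify its location in one-card terms. We conjecture that it is always $t_*$ on vertex-transitive graphs.

**Outline.** Theorem 4 shows that a small positive fraction of the deck is mixed just after time $t_*$. By positivity, the whole deck then mixes as soon as its typical density is $e^{o(n\log n)}$. A concentration inequality gives a zero–one law for this last property, which yields cutoff.

## 2. Preliminaries

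### The octopus inequality

In any unitary representation of the symmetric group of $V$, put
$$\nabla_{xy}=1-(xy),\qquad \Delta(w)=\sum_{x<y}w(x,y)\nabla_{xy},\qquad L=\Delta(c).$$
Then $\langle f,\nabla_{xy}f\rangle=\frac12\|f-(xy)f\|^2$. On functions of card arrangements, $-L$ is the generator of the shuffle.

The octopus inequality [CLR] states that, for nonnegative weights $(p_y)_{y\ne x}$,
$$\sum_{y<y'}p_yp_{y'}\nabla_{yy'}\le\Big(\sum_yp_y\Big)\sum_yp_y\nabla_{xy}.$$
We use two known consequences.

First, summing over $x$ gives $\Delta(P^2)\le2\Delta(P)$ for every symmetric stochastic matrix $P$. Iterating from $P=I-s2^{-r}h$ and letting $r\to\infty$ gives
$$\Delta(P_s)\le sL\qquad(s\ge0).\tag{1}$$
This is proved in [HKS], building on [AK, HS].

Second, let $W\subset V$. Eliminating the other vertices by star–mesh transformations gives a network $c^W$ on $W$ with
$$\Delta(c^W)\le L.\tag{2}$$
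Its Laplacian satisfies $\langle v,h^Wv\rangle=\min\langle\tilde v,h\tilde v\rangle$, where the minimum is over extensions of $v$ to $V$. The minimizing extension is linear in $v$ and does not decrease the norm. Hence $h^W$ has at most $\operatorname{rank}\Pi_\Lambda$ eigenvalues below $\Lambda$.

### Levels

The irreducible representation $S^\alpha$, $\alpha\vdash n$, has dimension $d_\alpha$ and *level* $j=n-\alpha_1$. Let $\alpha^*$ be $\alpha$ without its first row. Counting tableaux gives $d_\alpha\le\binom njd_{\alpha^*}$.

By Young's rule, $S^\alpha$ occurs in $\ell^2(\Omega_k)$ exactly when $j\le k$. If $j=k$, or if $j\le k\le n/2$, its multiplicity is $\binom kjd_{\alpha^*}$.

Let $H_k$ be the level-$k$ part of $\ell^2(\Omega_k)$. Summing out a coordinate is an equivariant map to $\ell^2(\Omega_{k-1})$, so it annihilates $H_k$. Thus
$$H_k\subset(\mathbf 1^\perp)^{\otimes k}.\tag{3}$$

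We need the following form of the Hermon–Salez comparison. We claim no novelty for it (see [A]). The appendix gives a proof to keep the paper self-contained.

**Proposition 5.** *There is an absolute constant $c_0>0$ such that $L\ge c_0\lambda j$ on every irreducible representation of level $j$.*

### Extension by zero

For a symmetric stochastic matrix $P$ and real $F\in\ell^2(\Omega_k)$, put
$$\mathcal D(F)=\frac12\sum_{x\in\Omega_k}\sum_i\sum_{y\notin x}P(x_i,y)\big(F(x)-F(x^{i\to y})\big)^2,$$
where $x^{i\to y}$ is $x$ with $x_i$ replaced by $y$. Then
$$\langle F,\Delta(P)F\rangle\ge\mathcal D(F)=\Big\langle F,\Big(\sum_i(I-P)_i-w\Big)F\Big\rangle,\qquad w(x)=\sum_{i\ne j}P(x_i,x_j).\tag{4}$$
The inequality drops swaps between two labelled cards. In the equality, $w$ accounts for the jumps that leave $\Omega_k$.

### A permanent bound

**Lemma 6.** *Let $P$ be symmetric and stochastic with positive entries, and put $Q_t=e^{-t(I-P)}$. The exclusion process $(A_t)$ with rates $P$ satisfies, for $t>0$ and $|A|=|B|=j$,*
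$$\mathbb P_A(A_t=B)\le e^j\operatorname{per}Q_t[A,B].$$

*Proof.* For $u\ge0$ put $u_t=Q_tu$ and $U_t(A)=\prod_{x\in A}u_t(x)$. With $\mathcal L$ the exclusion generator,
$$(\partial_t-\mathcal L)U_t(A)=\sum_{\{x,y\}\subset A}P(x,y)(u_t(x)-u_t(y))^2\prod_{v\in A\setminus\{x,y\}}u_t(v)\ge0.$$
This gives Liggett's inequality $\mathbb E_A\prod_{y\in A_t}u(y)\le U_t(A)$ [Li].

By Sinkhorn's theorem, $Q_t[A,B]=\operatorname{diag}(a)M\operatorname{diag}(b)$ with $a,b>0$ and $M$ doubly stochastic. Take $u=1/b$ on $B$ and $u=0$ elsewhere. Then
$$\mathbb P_A(A_t=B)\le\prod_xa_x\prod_yb_y=\frac{\operatorname{per}Q_t[A,B]}{\operatorname{per}M}.$$
The van der Waerden bound of Egorychev and Falikman gives $\operatorname{per}M\ge j!/j^j\ge e^{-j}$; see [G]. ∎

## 3. Proof of Theorem 4

We split the cards into isolated and crowded ones. Isolated cards move almost independently, and crowded cards carry a large Dirichlet energy. The splitting is a version of the IMS localization used for Schrödinger operators, with a random threshold.

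Assume that $F$ is real and $\|F\|=1$. Set
$$s=\delta/\Lambda,\qquad P=P_s,\qquad a=1-e^{-\delta},\qquad R=\min(P,1-a),\qquad\gamma=\delta^2/24,$$
where the minimum is taken by functional calculus. We will prove that
$$\Big\langle F,\Big(\sum_i(I-R)_i-w\Big)F\Big\rangle\ge(a-12\gamma)k.\tag{5}$$

This suffices. Indeed, $I-P=\min(I-P,a)+(I-R)-a$, and
$$\min(I-P,a)=I-e^{-s\min(h,\Lambda)}\ge s\min(h,\Lambda)-\delta^2/2.$$
So (1), (4) and (5) give
$$s\langle F,LF\rangle\ge s\Big\langle F,\sum_i\min(h,\Lambda)_iF\Big\rangle-\delta^2k,$$
which is the theorem.

Since $I-R\ge a$, (5) is clear for $k=1$. Let $k\ge2$.

### Step 1: localization

The matrix $g=\sum_{r\ge0}2^{-r-1}P^r$ is symmetric and stochastic with positive entries. Entrywise, $Pg\le2g$ and $P\le4g$. For a threshold $\theta>0$ define
$$\varphi_i(x)=\sum_{j\ne i}g(x_i,x_j),\qquad S(x)=\{i:\varphi_i(x)\ge\theta\},\qquad F_S=F\,\mathbf 1_{\{S(x)=S\}}.$$

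We claim that there are $b=b(\delta)$ and $\theta\in[\gamma e^{-b},\gamma]$ such that
$$\Big|\Big\langle F,\sum_iR_iF\Big\rangle-\sum_S\Big\langle F_S,\sum_iR_iF_S\Big\rangle\Big|\le3\gamma k.\tag{6}$$

Choose a polynomial $q(u)=\sum q_ru^r$ within $\gamma$ of $\min(u,1-a)$ on $[0,1]$. Replacing $R$ by $q(P)$ changes the left side of (6) by at most $2\gamma k$.

Put $N=\sum|q_r|P^r$. For some $C=C(\delta)$, the row sums of $N$ are at most $C$, and $Ng\le Cg$ entrywise. After the replacement, the left side of (6) is at most
$$\sum_{x,i,y}N(x_i,y)\,|F(x)F(x^{i\to y})|\,\mathbf 1\{S(x)\ne S(x^{i\to y})\}.$$
By symmetry, we may keep only the moves in which some index enters $S$, at the cost of a factor $2$. By Cauchy–Schwarz, the sum is then at most
$$2\sqrt{Ck}\,\Big(\sum_xF(x)^2\,\kappa_\theta(x)\Big)^{1/2},\qquad\kappa_\theta(x)=\sum_{i,y,j}N(x_i,y)\mathbf 1\{\varphi_j(x)<\theta\le\varphi_j(x^{i\to y})\}.$$

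Choose $\log\theta$ uniformly in $[\log\gamma-b,\log\gamma]$. For positive $u,u'$,
$$\mathbb P(u<\theta\le u')\le\frac{(u'-u)_+}{bu}.$$
For each $j$, separating the term $i=j$ from the terms $i\ne j$ gives
$$\sum_{i,y}N(x_i,y)\big(\varphi_j(x^{i\to y})-\varphi_j(x)\big)_+\le\sum_{l\ne j}(Ng)(x_j,x_l)+\sum_{i\ne j}(Ng)(x_i,x_j)\le2C\varphi_j(x).$$
Hence $\mathbb E\kappa_\theta(x)\le2Ck/b$ for every $x$. With $b=8C^2/\gamma^2$, some $\theta$ satisfies (6). Fix this $\theta$.

### Step 2: crowded cards

Fix $S$ with $j=|S|\ge1$, and freeze the coordinates outside $S$. Let $u=F_S(\cdot,x_{S^c})\in\ell^2(\Omega_j)$. We claim that, if $\rho(\delta)$ is small enough,
$$\mathcal D(u)\ge(a-\gamma)j\|u\|^2.\tag{7}$$
Here $\mathcal D$ is the $j$-card form on all of $V$.

Put $t=\gamma^{-1}\log(4e)$ and $Q=e^{-t(I-P)}$, and take $\rho(\delta)=\frac12\gamma e^{-b-2at}$. On the range of $I-\Pi_\Lambda$ we have $Q\le e^{-at}$. If $v$ is supported on a set $B$ with $|B|\le2k/\theta$, then
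$$\|\Pi_\Lambda v\|^2\le\|v\|^2\sum_{y\in B}\Pi_\Lambda(y,y)\le e^{-2at}\|v\|^2.$$
Therefore
$$\|Qv\|\le2e^{-at}\|v\|\qquad\text{whenever }|\operatorname{supp}v|\le2k/\theta.\tag{8}$$

Normalize $\|u\|=1$. For a $j$-set $A$, let $U(A)$ be the $\ell^2$-norm of $u$ over the orderings of $A$. By the triangle inequality, the exclusion Dirichlet form of $U$ is at most $\mathcal D(u)$.

Define a unit vector in $\ell^2(\Omega_j)$ by $\tilde U(x)=U(\{x_i:i\in S\})/\sqrt{j!}$. Jensen's inequality for the spectral measure of $U$, followed by Lemma 6, gives
$$e^{-t\mathcal D(u)}\le\sum_{A,B}U(A)U(B)\,\mathbb P_A(A_t=B)\le e^j\langle\tilde U,Q^{\otimes S}\tilde U\rangle.\tag{9}$$

Every $x$ in the support of $\tilde U$ has $\varphi_i(x)\ge\theta$ for all $i\in S$, because this condition is symmetric in those coordinates. For each such $x$, choose a set $E(x)\subset S$ maximizing the cut $\sum_{i\in E,\,l\in S\setminus E}g(x_i,x_l)$.

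Moving one index across the cut cannot increase it. So, for $E=E(x)$, every $x_i$ with $i\in E$ lies in
$$\Big\{y:\sum_{l\in[k]\setminus E}g(y,x_l)\ge\theta/2\Big\}.$$
This set has size at most $2k/\theta$ and depends only on the coordinates outside $E$. The same holds with $S\setminus E$ in place of $E$.

Put $\tilde U_E=\tilde U\mathbf 1_{\{E(x)=E\}}$. Apply (8) in each coordinate of $E$, with the coordinates outside $E$ frozen, and do the same for $S\setminus E$. This gives
$$\langle\tilde U_E,Q^{\otimes S}\tilde U_E\rangle\le\|Q^{\otimes E}\tilde U_E\|\,\|Q^{\otimes(S\setminus E)}\tilde U_E\|\le(2e^{-at})^j\|\tilde U_E\|^2.$$
The operator $Q^{\otimes S}$ is positive semidefinite, and there are $2^j$ pieces with disjoint supports. Hence $\langle\tilde U,Q^{\otimes S}\tilde U\rangle\le(4e^{-at})^j$. With (9), this proves (7).

### Step 3: conclusion

Let $w_S$ be the part of $w$ with both indices in $S$. On the support of $F_S$,
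$$w\le w_S+8\sum_{i\notin S}\varphi_i\le w_S+8\gamma k.$$
Use $I-R\ge a$ for $i\notin S$, and $I-R\ge I-P$ for $i\in S$. Then (4) and (7) give
$$\Big\langle F_S,\Big(\sum_i(I-R)_i-w\Big)F_S\Big\rangle\ge(a-9\gamma)k\|F_S\|^2.$$
Summing over $S$ and using (6) proves (5). ∎

For $\Lambda=\lambda$ we have $\Pi_\Lambda(x,x)=1/n$. By (3), on every connected graph,
$$L\ge(1-\delta)\lambda j\quad\text{on every representation of level }j\le\rho(\delta)n.\tag{10}$$

## 4. From a fraction of the deck to the whole deck

In this section the graphs are delocalized. Fix $\varepsilon\in(0,\frac12)$ and put $\delta=\varepsilon/8$ and $\rho=\rho(\delta)$.

**Lemma 7.** *For $t\ge t_*+\varepsilon T$,*
$$\sum_{1\le j\le\rho n}\binom nj\operatorname{Tr}_{H_j}e^{-2tL}\le n^{-\varepsilon+o(1)}.$$

*Proof.* It suffices to take $t=t_*+\varepsilon T$. Then $T\le2t\le4T$ and $z(2t)\le n^{-1-2\varepsilon}$. Given $j$, put
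$$N=\max\big(1,\lfloor\rho n/(Kj)\rfloor\big),\qquad\Lambda=\min(\lambda_N,2\lambda).$$
The rank of $\Pi_\Lambda$ is at most $N$. If $N=1$, its diagonal is $1/n$. Otherwise its diagonal is at most $KN/n\le\rho/j$. In both cases Theorem 4 applies with $k=j$. By (3) and the min–max principle,
$$\operatorname{Tr}_{H_j}e^{-2tL}\le\Big(e^{2t\delta\Lambda}\sum_{i\ge1}e^{-2t\min(\lambda_i,\Lambda)}\Big)^j.$$

We have $e^{2t\delta\Lambda}\le n^\varepsilon$. Also $Ne^{-2t\lambda_N}\le z(2t)$ and $ne^{-4\lambda t}\le e^{-2\lambda t}\le z(2t)$. Hence
$$\sum_{i\ge1}e^{-2t\min(\lambda_i,\Lambda)}\le\Big(2+\frac nN\Big)z(2t)\le\frac{4Kj}\rho\,n^{-1-2\varepsilon}.$$
Since $\binom nj\le(en/j)^j$, the $j$-th term of the sum is at most $(4eK\rho^{-1}n^{-\varepsilon})^j$. ∎

Let $f_t=n!\,\mu_t$ be the density of $\sigma_t$.

**Proposition 8.** *Let $\beta=c_0\varepsilon\rho$. For large $n$ and all $t\ge t_*+\varepsilon T$,*
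$$d(t+\varepsilon T)\le\mu_t(f_t>n^{\beta n})+n^{-\beta}.$$
*In particular, if also $D(t)=o(n\log n)$, then $d(t+\varepsilon T)\to0$.*

*Proof.* In this proof, norms and expectations refer to the uniform probability on permutations. Put $k=\lfloor\rho n\rfloor$. Let $\mathcal A$ be the average, over all $k$-sets of cards, of the conditional expectation given the positions of those cards.

The operator $\mathcal A$ is convolution with a nonnegative class function. On the $\alpha$-isotypic component it acts as the multiplicity of $S^\alpha$ in $\ell^2(\Omega_k)$ divided by $d_\alpha$. This scalar is zero at levels above $k$. At level $j\le k$ it equals
$$\binom kj\frac{d_{\alpha^*}}{d_\alpha}\ge\binom kj\Big/\binom nj\ge(\rho/3)^j.$$
By Plancherel's formula and Lemma 7,
$$\langle f_t,\mathcal Af_t\rangle=\sum_{j=0}^k\binom kj\operatorname{Tr}_{H_j}e^{-2tL}\le2.$$

Let $g=f_t\mathbf 1\{f_t\le n^{\beta n}\}$. Since $0\le g\le f_t$ and $\mathcal A$ has nonnegative entries, $\langle g,\mathcal Ag\rangle\le2$ as well. So for $j\le k$, the level-$j$ part of $g$ has squared norm at most $2(3/\rho)^j$. Moreover $\|g\|_2^2\le n^{\beta n}$. Proposition 5 now gives, for large $n$,
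$$\|e^{-\varepsilon TL}g-\mathbb Eg\|_2^2\le2\sum_{j\ge1}\big(3\rho^{-1}n^{-2c_0\varepsilon}\big)^j+n^{\beta n-2c_0\varepsilon\rho n}\le n^{-2\beta}.$$
The remainder $f_t-g$ is nonnegative, and its mass $\mu_t(f_t>n^{\beta n})$ is preserved by the semigroup. This proves the first assertion.

The second follows from Markov's inequality, which gives $\mu_t(f_t>n^{\beta n})\le(D(t)+1)/(\beta n\log n)$. ∎

## 5. Concentration and the proof of Theorem 1

Let $\mu^{xy}$ be the image of $\mu$ under multiplication by $(xy)$. Differentiating the entropy gives, for $s>0$,
$$-D'(s)=\sum_{x<y}c(x,y)\,{\rm KL}(\mu_s\,\|\,\mu_s^{xy}).\tag{11}$$
This holds for left multiplication by the forward equation, and for right multiplication by the backward equation.

Part (i) of the next lemma bounds gradients by entropy production, an idea familiar from random walks on infinite groups [EK]. Deriving cutoff from concentration of the density is in the spirit of Salez [Sa].

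**Lemma 9.** *The following hold on every connected graph at every time $t$, and hence also at equilibrium.*

*(i) If every transposition changes $\Phi$ by at most $1$, then $\operatorname{Var}\Phi(\sigma_t)\le\frac12\log n!$.*

*(ii) For any functions $\psi_x$ on $V$, $\operatorname{Var}\sum_x\psi_x(\sigma_t(x))\le2\sum_x\operatorname{Var}\psi_x(\sigma_t(x))$.*

*Proof.* Put $\Phi_s(\sigma)=\sum_\pi\mu_s(\pi)\Phi(\pi\sigma)$. The quadratic variation of the martingale $\Phi_{t-u}(\sigma_u)$ gives
$$\operatorname{Var}\Phi(\sigma_t)=\int_0^t\sum_{x<y}c(x,y)\,\mathbb E\big[\big(\Phi_s((xy)\sigma_{t-s})-\Phi_s(\sigma_{t-s})\big)^2\big]\,ds.\tag{12}$$

For (i), write $\tau=(xy)$. Then
$$\Phi_s(\tau\sigma)-\Phi_s(\sigma)=\frac12\sum_\pi\big(\mu_s(\pi)-\mu_s(\pi\tau)\big)\big(\Phi(\pi\tau\sigma)-\Phi(\pi\sigma)\big).$$
Its absolute value is at most $\|\mu_s-\mu_s^{xy}\|_{\rm TV}$. By Pinsker's inequality and (11), the integrand in (12) is at most $-D'(s)/2$. Now use $D(0)=\log n!$.

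For (ii), $\Phi_s$ is a sum of one-card functions, and a swap changes at most two of them. Use $(u+v)^2\le2u^2+2v^2$, and then apply (12) to each summand. ∎

**Lemma 10.** *On delocalized graphs, $d(t_*-\varepsilon T)\to1$ for every $\varepsilon\in(0,\frac12)$.*

*Proof.* Put $t=t_*-\varepsilon T$ and $M=nz(2t)\ge n^{2\varepsilon}$. Let $\psi_x(y)=nP_t(x,y)-1$, so that $\sum_{x,y}\psi_x(y)^2=nM$. The statistic $\sum_x\psi_x(\sigma(x))$ has mean $M$ under $\mu_t$ and mean $0$ at equilibrium.

The matrix $P_t=\int_0^\infty te^{-t\Lambda}\Pi_\Lambda\,d\Lambda$ is positive semidefinite. So delocalization and Cauchy–Schwarz give
$$n\max_{x,y}P_t(x,y)\le K(1+z(t))\le K(1+\sqrt M).$$
By Lemma 9(ii), both variances are at most $2KM(1+\sqrt M)=o(M^2)$. Chebyshev's inequality finishes the proof. ∎

**Proof of Theorem 1.** Fix $p\in(0,1)$ and $\varepsilon\in(0,\frac12)$, and let $n$ be large. Proposition 8 at time $\max(t_*+\varepsilon T,t_{\rm ent})$ gives
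$$t_{\rm mix}(p)\le\max(t_*,t_{\rm ent})+2\varepsilon T.$$
Lemma 10 gives $t_*\le t_{\rm mix}(p)+\varepsilon T$. Since $t_*\ge T/2$ and $\varepsilon$ is arbitrary, it remains to prove that $t_{\rm ent}\le t_{\rm mix}(p)+3\varepsilon T$.

Put $t=t_{\rm mix}(p)+2\varepsilon T$. Then $t\ge t_*+\varepsilon T$ and $d(t)\le p$. With $\beta$ as in Proposition 8, let $B=\{f_t>n^{\beta n}\}$. Its uniform measure is at most $n^{-\beta n}$.

Suppose that $B$ is nonempty. Let $\Phi(\sigma)$ be the least number of arbitrary transpositions needed to take $\sigma$ into $B$. A ball of radius $r$ in this metric has at most $n^{2r}$ elements. So $\{\Phi<\beta n/4\}$ has uniform measure at most $n^{-\beta n/2}$, and therefore
$$\mu_t(\Phi\ge\beta n/4)\ge1-p-o(1).$$
By Lemma 9(i),
$$\mu_t(B)\,\mu_t(\Phi\ge\beta n/4)\,(\beta n/4)^2\le\operatorname{Var}\Phi(\sigma_t)\le\tfrac12n\log n.$$
Thus $\mu_t(B)=O(n^{-1}\log n)$, and Proposition 8 gives
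$$d(t+\varepsilon T)=O(n^{-\beta}+n^{-1}\log n).$$

Finally, $D(u)\le1+d(u)\log n!$ for all $u$. To see this, split $\mu_u$ into its overlap with the uniform law and a remainder, and use convexity. Hence $D(t+\varepsilon T)\le n$, as required. ∎

## 6. Proof of Theorem 2

In case (a), splitting the spectrum at $3\lambda$ gives
$$z((1+2\varepsilon)T)\le n^{-1-2\varepsilon+o(1)}+n^{-2},$$
so $t_*\sim T/2$. In case (b), all $n-1$ nonzero eigenvalues are $(1+o(1))\lambda$, so $t_*\sim T$. By Proposition 8 and Lemma 10, it suffices in both cases to prove that
$$D(T/2)=o(n\log n).\tag{13}$$

Choose $s\in(0,T/2)$ with $-D'(s)\le2\lambda n$, and put $\mu=\mu_s$. Let transpositions act on sites. Symmetrizing (11) gives
$$\sum_{x<y}c(x,y)\sum_\sigma\big(\mu(\sigma)-\mu^{xy}(\sigma)\big)\log\frac{\mu(\sigma)}{\mu^{xy}(\sigma)}\le4\lambda n.\tag{14}$$

Fix $\eta\in(0,1)$. For $W\subset V$ with $|W|\ge\eta n$, let $\omega$ be the arrangement of the cards on $V\setminus W$. Put
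$$p(x,a)=\mu(\text{card }a\text{ is at }x\mid\omega),\qquad x\in W.$$
This random matrix has row sums $1$ and column sums at most $1$. Call an entry *heavy* if it is at least $n^{\eta-1}$. Let $\mathfrak h(W)$ be the expected sum of the heavy entries. We claim that
$$\mathfrak h(W)=o(n)\quad\text{uniformly in }W.\tag{15}$$

Given (15), there is $x\in W$ such that the card at $x$ has entropy at least $(1-\eta-o(1))\log n$ conditionally on $\omega$. Start from $W=V$ and reveal such sites one at a time, until fewer than $\eta n$ remain. By the chain rule, $\mu$ has entropy at least $((1-\eta)^2-o(1))n\log n$. As $\eta$ is arbitrary and $D$ is decreasing, (13) follows.

To prove (15), take $x,y\in W$. The map $\sigma\mapsto(\omega,\text{card at }x)$ sends $\mu$ to $\mu(\omega)p(x,a)$ and $\mu^{xy}$ to $\mu(\omega)p(y,a)$. We apply the data-processing inequality to this map.

**Case (a).** Put $v=\sqrt p$ entrywise. Combine (14), the inequality $(u-u')\log(u/u')\ge4(\sqrt u-\sqrt{u'})^2$, and (2). With counting measure on permutations, this gives
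$$\mathbb E\sum_a\langle v(\cdot,a),h^Wv(\cdot,a)\rangle\le2\langle\sqrt\mu,\Delta(c^W)\sqrt\mu\rangle\le2\langle\sqrt\mu,L\sqrt\mu\rangle\le\lambda n.$$
Fix $A$, and let $\Pi'$ be the spectral projection of $h^W$ onto $[0,A\lambda)$. Its rank is at most $N=\operatorname{rank}\Pi_{A\lambda}=n^{o(1)}$, and
$$\mathbb E\|(I-\Pi')v\|_{\rm HS}^2\le n/A.$$

Let $v'$ be the heavy part of $v$. Each row and column of $v'$ has Euclidean norm at most $1$ and at most $n^{1-\eta}$ nonzero entries. Schur's test gives $\|v'\|_{\rm op}\le n^{(1-\eta)/2}$. Therefore
$$\|v'\|_{\rm HS}^2=\langle\Pi'v',v\rangle+\langle v',(I-\Pi')v\rangle\le\sqrt N\,n^{1-\eta/2}+\sqrt n\,\|(I-\Pi')v\|_{\rm HS}.$$
So $\mathfrak h(W)\le o(n)+n/\sqrt A$. Since $A$ is arbitrary, (15) follows.

**Case (b).** Let $J$ be the matrix with all entries $1/n$. The hypothesis gives $\|h/\lambda-(I-J)\|=o(1)$. The rate matrix is $c=\operatorname{diag}(h)-h$, so $\xi:=\|c/\lambda-J\|=o(1)$. Put $M=\min(\log n,1/\xi)$. Then
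$$\eta\,\mathfrak h(W)-\xi n\le\mathbb E\sum_{x,y\in W}\ \sum_{a:\,(x,a)\text{ heavy}}\frac{c(x,y)}\lambda\,p(x,a).$$

By (14), the terms with $p(y,a)\le p(x,a)/M$ contribute $O(n/\log M)$.

In every other term, both entries are at least $n^{\eta-1}/M$, and $p(x,a)\le\sqrt{M\,p(x,a)p(y,a)}$. Each column has at most $Mn^{1-\eta}$ entries of this size. On vectors with such a support, the quadratic form of $c/\lambda$ is at most $Mn^{-\eta}+\xi$ times the squared norm. So these terms contribute at most $n\sqrt M(Mn^{-\eta}+\xi)=o(n)$. This proves (15). ∎

## 7. Proof of Theorem 3

**Upper bound.** If there are few slow modes, apply Theorem 2(a) and forget the labels. Now let $m=n^{o(1)}$ and let the graph be arbitrary.

Let $\mathcal X$ be the set of arrangements, so that $|\mathcal X|\le m^n$. Let $r_j$ be the dimension of the level-$j$ part of $\ell^2(\mathcal X)$. The symmetric group acts transitively on $\mathcal X$, so the projection onto that part has constant diagonal. Hence the level-$j$ part of the density of any point mass has squared norm $r_j$ under the uniform law.

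By Young's rule, the multiplicity of $S^\alpha$ counts semistandard tableaux of shape $\alpha$ with the content of the deck. Such a tableau is determined by its rows below the first. With $s_\nu$ the Schur polynomial, we get
$$r_j\le\binom nj\sum_{\nu\vdash j}d_\nu\,s_\nu(1^m)=\binom njm^j.$$

Take $t=(\frac12+\varepsilon)T$, choose $\delta$ with $(1+2\varepsilon)(1-\delta)\ge1+\varepsilon$, and put $\rho=\rho(\delta)$. Use (10) at levels up to $\rho n$ and Proposition 5 above them. The $\chi^2$-distance at time $t$ is at most
$$\sum_{j\ge1}(mn^{-\varepsilon})^j+m^nn^{-c_0\rho n}\longrightarrow0.$$

**Lower bound.** We use Wilson's method [W], as in [HKS]. Choose a union of types containing $k$ cards, with $n^{1-o(1)}\le k\le n/2$.

If $\lambda$ has multiplicity $r$, its eigenprojection has diagonal at most $2Kr/n$. Normalizing a Gaussian vector in this eigenspace gives a unit eigenvector $\phi$ with $\|\phi\|_\infty\le n^{-1/2+o(1)}$. Hence $\|\phi\|_1\ge n^{1/2-o(1)}$.

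We may assume that at least half the entries of $\phi$ are nonnegative. Start the $k$ cards on the set $A$ where $\phi$ is largest. Then
$$\sum_{x\in A}\phi(x)\ge\frac k{2n}\|\phi\|_1\ge n^{1/2-o(1)}.$$
At time $t=(\frac12-\varepsilon)T$, the statistic $\sum_{x\in A}\phi(\sigma_t(x))$ has mean at least $n^{\varepsilon-o(1)}$. At equilibrium its mean is $0$. By Lemma 9(ii), both variances are at most $2$. The statistic depends only on the types of the cards, so the total-variation distance tends to $1$. ∎

## Appendix. Proof of Proposition 5

Put $\gamma=1/72$. Fix $\theta>0$ such that $\ell=\theta^{-2}$ is an integer and $e^2\sqrt5\,\theta^{1/8}<\frac12$. Put $b=1/(2\ell)$.

### Long first row: $\alpha_1\ge bn$

Let $k=n-\alpha_1$, and take $P=P_s$ with $e^{-s\lambda}=b/4$. If $B$ is the set of entries of $x\in\Omega_k$, then
$$w(x)\le\langle\mathbf 1_B,P\mathbf 1_B\rangle\le k^2/n+bk/4\le(1-3b/4)k.$$
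By (1), (3) and (4), on $H_k$ we have $sL\ge(1-b/4)k-(1-3b/4)k=bk/2$. This is the required bound.

### Short first row: $\alpha_1<bn$

Choose, in order, an integer $m$ and positive constants $A,r,c_1$ with
$$\frac6{\gamma\sqrt m}\le\theta,\qquad4me^{-A}\le\gamma^2,\qquad(18mr)^2\le\frac\gamma{16},\qquad\frac{4Ac_1}{r^2}\le\frac{\gamma^2}{4m}.$$
For $n<e^A$, the bound $L\ge\lambda$ of [CLR] suffices. Let $n\ge e^A$, and suppose that a unit vector $f\in S^\alpha$ has $\langle f,Lf\rangle\le c_1\lambda n$. We derive a contradiction.

**Two families of blocks.** Put $P=P_{A/\lambda}$, whose entries are at most $2e^{-A}$. Put $\varrho(x,y)=\|f-(xy)f\|$, with $\varrho(x,x)=0$. Conjugating transpositions shows that $\varrho(x,y')\le2\varrho(x,y)+\varrho(y,y')$.

Call a pair *close* if $\varrho\le r$, and *far* otherwise. By (1),
$$\sum_{(x,y)\text{ far}}P(x,y)\le4Ac_1n/r^2\le\gamma^2n/(4m).$$

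Take a maximal family of disjoint $m$-sets $B_1,\dots,B_q$, each consisting of points close to a common point. Each point of the uncovered set $U$ is close to fewer than $m$ points of $U$. So
$$|U|^2/n\le\langle\mathbf 1_U,P\mathbf 1_U\rangle\le2e^{-A}mn+\gamma^2n/(4m)\le\gamma^2n,$$
and $|U|\le\gamma n$.

Sample $\zeta(x)\sim P(x,\cdot)$ independently. Put $B_j'=\zeta^{-1}(B_j)$ and $N(i,j)=|B_i\cap B'_j|/m$. The matrix $\mathbb EN$ is within $e^{-A}\le\theta$, in operator norm, of the constant matrix $m/n$. With positive probability all of the following hold:

1. $\|N-\mathbb EN\|_{\infty\to1}\le3nm^{-3/2}$.
2. $\sum_j\big||B'_j|-m\big|\le4n/\sqrt m$.
3. At most $\gamma n/m$ pairs $(x,\zeta(x))$ are far.

The first fails with probability at most $4^qe^{-9n/(2m)}<\frac14$, by Hoeffding's inequality and a union bound over sign vectors. Each of the others fails with probability at most $\frac14$ by Markov's inequality; note that $|B_j'|$ has mean $m$ and variance at most $m$. Fix such a $\zeta$.

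Grothendieck's theorem [P] gives, for every real matrix $X$, probability vectors $p,p'$ such that
$$|u^{\mathsf T}Xv|\le2\|X\|_{\infty\to1}\|u\|_{L^2(p)}\|v\|_{L^2(p')}.$$
Apply it to $N-\mathbb EN$, and delete the rows and columns of weight above $m/(\gamma n)$. There are at most $\gamma n/m$ of each. On the remaining indices,
$$N=\tfrac mn\mathbf 1\mathbf 1^{\mathsf T}+E,\qquad\|E\|\le\theta+\frac6{\gamma\sqrt m}\le2\theta.\tag{16}$$

Also delete each $B_j'$ whose size is outside $[m/2,3m/2]$, or which contains an $x$ with $(x,\zeta(x))$ far. The two remaining families cover at least $(1-2\gamma)n$ and $(1-5\gamma)n$ sites respectively.

Every remaining block $B$ has $\varrho$-diameter at most $9r$. Hence $\|f-\mathrm{Sym}_Bf\|\le18mr$, where $\mathrm{Sym}_B$ averages over the permutations of $B$.

**A lower bound.** Within either family the projections $\mathrm{Sym}_B$ commute. The operator $\sum_B|B|(1-\mathrm{Sym}_B)$ has expectation at most $\gamma n/16$ in $f$. So its spectral projection onto $[0,\gamma n]$ moves $f$ by at most $\frac14$. The product of the two spectral projections, one for each family, therefore has norm at least $\frac12$.

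Each of them is a sum of at most $2^q$ joint eigenprojections. Each such eigenprojection is dominated by $\mathrm{Sym}_{\mathcal Q}=\prod_{B\in\mathcal Q}\mathrm{Sym}_B$, for a subfamily $\mathcal Q$ that omits at most $\gamma n$ further sites. Hence there are subfamilies $\mathcal Q,\mathcal Q'$ with
$$\|\mathrm{Sym}_{\mathcal Q}\mathrm{Sym}_{\mathcal Q'}\|_{S^\alpha}\ge\tfrac12\,4^{-q}\ge2^{-n}.\tag{17}$$
The set $Y$ of sites missed by at least one of them has $|Y|\le9\gamma n=n/8$.

**An upper bound.** Let $\Pi$ be the projection on $\mathbb C^V$ that averages over each block of $\mathcal Q$ and fixes the other coordinates. Define $\Pi'$ likewise. Let $\iota:\ell^2(\Omega_n)\to(\mathbb C^V)^{\otimes n}$ be extension by zero. Then
$$\iota^*\Pi^{\otimes n}\iota=\kappa\,\mathrm{Sym}_{\mathcal Q},\qquad\kappa=\prod_{B\in\mathcal Q}\frac{|B|!}{|B|^{|B|}}\ge e^{-n}.$$

Let $Z$ be diagonal with independent uniform phases, with moduli $\theta$ on $Y$ and $1$ elsewhere. Then $\iota\iota^*=\mathbb E[(\det Z)^{-1}Z^{\otimes n}]$.

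The map $\iota$ commutes with permuting coordinates, and the left and right isotypic components of $\ell^2(\Omega_n)$ coincide. By Schur–Weyl duality, the norm of $X^{\otimes n}$ on the $\alpha$-isotypic component is $\prod_is_i(X)^{\alpha_i}$, where $s_1\ge s_2\ge\cdots$ are the singular values. Since $\|\Pi Z\Pi'\|\le1$ and $\ell\alpha_1\le n/2$,
$$\|\mathrm{Sym}_{\mathcal Q}\mathrm{Sym}_{\mathcal Q'}\|_{S^\alpha}\le e^{2n}\theta^{-n/8}\max_Zs_\ell(\Pi Z\Pi')^{n/2}.\tag{18}$$

Up to an error of norm $\theta$, the operator $\Pi Z\Pi'$ equals $\Pi Z\mathbf 1_{Y^c}\Pi'$. In terms of the normalized block indicators, the latter is a matrix $\Gamma$ with $|\Gamma(i,j)|\le\sqrt2N(i,j)$.

If $\Gamma$ has rank less than $\ell$, then $s_\ell(\Gamma)=0$. Otherwise, let $u_i,v_j\in\mathbb C^\ell$ be the rows of the matrices formed by its first $\ell$ left and right singular vectors. Then
$$\sum_i|u_i|^2=\sum_j|v_j|^2=\sum_{i,j}|\langle u_i,v_j\rangle|^2=\ell.$$
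Omitting zero rows, Cauchy–Schwarz gives
$$\ell\,s_\ell(\Gamma)\le\sqrt2\sum N(i,j)|\langle u_i,v_j\rangle|\le\sqrt2\Big(\sum N(i,j)|u_i||v_j|\Big)^{1/2}\Big(\sum N(i,j)\frac{|\langle u_i,v_j\rangle|^2}{|u_i||v_j|}\Big)^{1/2}.$$

By (16), the first sum on the right is at most $2\ell$. In the second, the constant part of $N$ contributes at most $(mq/n)\sqrt\ell\le\theta\ell$. The fraction is the inner product of $u_i\otimes\bar u_i/|u_i|$ and $v_j\otimes\bar v_j/|v_j|$, so $E$ contributes at most $2\theta\ell$.

Thus $s_\ell(\Gamma)\le\sqrt{12\theta}$, and $s_\ell(\Pi Z\Pi')\le5\sqrt\theta$. The right side of (18) is then at most $(e^2\sqrt5\,\theta^{1/8})^n<2^{-n}$, contradicting (17). Hence $L\ge c_1\lambda n$ on $S^\alpha$. ∎
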